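# Number Variance of Energy Levels on a Surface of Revolution and of Lattice Points in Thin Annuli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every ellipsoid of revolution other than the sphere, the number of normalized Laplace eigenvalues in a window of length $L$ at energy about $X$ has variance $2L\,(1+O(L^{-c}+(L/\sqrt X)^c))$, where $c>0$. This is the linear law predicted by Berry, in the whole range between the mean spacing and the saturation scale. We obtain the law $\kappa L$, with an explicit symmetry factor $\kappa$, for all analytic twist spheres of revolution with one equator whose Hamiltonian is not quadratic in the actions. We obtain it also for lattice points in thin annuli of any analytic oval which is not an ellipse centered at the origin. No average is taken over the shape or the center. The main step is a bound, with no logarithmic loss, for the number of pairs of periodic orbits of almost equal length.

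## 1. Introduction

Let $M$ be the two-sphere with the metric
$$
ds^2=\frac{a(x)^2}{1-x^2}\,dx^2+(1-x^2)\,d\varphi^2,\qquad -1\le x\le 1, \tag{1.1}
$$
where $a$ is positive and real-analytic on $[-1,1]$ and $a(\pm1)=1$. This is the usual normal form of an analytic sphere of revolution with a single, non-degenerate, equator. The ellipsoid
$$
x_1^2+x_2^2+\frac{x_3^2}{1+\mu}=1,\qquad \mu>-1, \tag{1.2}
$$
corresponds to $a(x)^2=1+\mu(1-x^2)$.

The geodesic flow on $M$ is integrable. In the action variables $|p_2|\le p_1$ its Hamiltonian is $H(p)^2$, where $H$ is homogeneous of degree one and equals 1 on the curve $p_1=g(p_2)$,
$$
g(I)=|I|+\frac1\pi\int_{x^2\le 1-I^2}\frac{\sqrt{1-I^2-x^2}}{1-x^2}\,a(x)\,dx . \tag{1.3}
$$
We will use two assumptions.

**Twist Hypothesis** (TH). $g''(I)\ne0$ *for* $|I|\le1$.

**Non-Quadratic Hypothesis** (NQ). $H^2$ *is not a quadratic form.*

Multiply the eigenvalues of $-\Delta$ by $\operatorname{Vol}M/4\pi$, so that their mean spacing becomes 1, and let $N(E)$ be their counting function. The *number variance* and the *spectral rigidity* are
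$$
\Sigma^2(L,X)=\frac1X\int_X^{2X}\bigl(N(E+L)-N(E)-L\bigr)^2\,dE, \tag{1.4}
$$
$$
\Delta_3(L,X)=\frac1X\int_X^{2X}\ \min_{c_1,c_2}\ \frac1L\int_0^L\bigl(N(E+s)-c_1-c_2s\bigr)^2\,ds\,dE .
$$

Berry and Tabor [BT] conjectured that the levels of a typical integrable system look locally like a Poisson process. Berry [Ber] predicted how far this behavior extends. For two degrees of freedom his prediction is
$$
\Sigma^2(L,X)\sim\kappa L\qquad\text{as}\quad L\to\infty,\quad L/\sqrt X\to0, \tag{1.5}
$$
and $\Delta_3\sim\kappa L/15$ in the same range. Here $\kappa$ is the multiplicity imposed by symmetry. For $L$ of order $\sqrt X$ the growth saturates. Berry's derivation expands $N(E)$ over periodic orbits and discards the interference between different orbits. For small $L$ the relevant orbits are almost as long as the Heisenberg time, and justifying this "diagonal approximation" is the main difficulty.

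Bleher and Lebowitz [BL1] formulated the corresponding problem for lattice points in a dilated oval, and treated the regimes in which $L/\sqrt X$ tends to a positive or infinite limit. For surfaces of revolution, the fluctuations on that scale are described by the almost periodic expansion of the Weyl remainder due to Bleher [Ble].

In the range (1.5), the results known to us for a fixed system concern quadratic Hamiltonians. For the ellipses $x_1^2+\theta x_2^2\le1$ and $L\ge X^\varepsilon$, Bleher and Lebowitz [BL2] proved (1.5) when $\theta$ is Diophantine, and showed that it fails when $\theta$ is rational or Liouville. Hughes and Rudnick [HR] and Wigman [Wig] proved Gaussian limit laws for circular and elliptic annuli whose width tends to zero slowly. For bounded $L$ there are the pair correlation theorems for flat tori [EMM], [Mar], [KMW]. More general ovals have been treated after randomizing the shape [Sin], [Maj] or the center [CLM], [CGG].

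Our first result concerns an explicit family of curved surfaces.

**Theorem 1.1.** *Let $M$ be the ellipsoid (1.2) with $\mu\ne0$. There is $c>0$ such that, uniformly for $1\le L\le\sqrt X$,*
$$
\Sigma^2(L,X)=2L\Bigl(1+O\bigl(L^{-c}+(L/\sqrt X)^c\bigr)\Bigr). \tag{1.6}
$$

No arithmetic condition on $\mu$ is needed. The factor 2 comes from the two signs of the angular momentum. The general statement for surfaces is the following.

**Theorem 1.2.** *Let the metric (1.1) satisfy TH and NQ. Then (1.5) holds, with a constant $\kappa\ge2$ given by (4.2).*

Now let $\Omega\subset\mathbf R^2$ be a compact convex domain containing the origin in its interior, whose boundary is real-analytic and has positive curvature. Fix $\alpha\in\mathbf R^2$, and let $N(E)$ be the number of points of $\mathbf Z^2+\alpha$ in the dilate of $\Omega$ of area $E$. Define $\Sigma^2$ and $\Delta_3$ as before.

**Theorem 1.3.** *Suppose that $\Omega$ is not an ellipse centered at the origin. Then the group $G$ of linear maps preserving $\Omega$ is finite, and (1.5) holds with*
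$$
\kappa=\sum_{h\in G}\operatorname{density}\{x\in\mathbf Z^2+\alpha:\ hx\in\mathbf Z^2+\alpha\}. \tag{1.7}
$$
*If all matrices in $G$ are rational, the relative error is as in (1.6).*

In particular $\Sigma^2\sim L$ for every analytic oval without linear symmetries, and for every $\alpha$. By [BL2], centered ellipses have to be excluded.

**Corollary.** *In each of Theorems 1.1–1.3, $\Delta_3(L,X)\sim\kappa L/15$ as $L\to\infty$, $L/\sqrt X\to0$. For the ellipsoids $\kappa=2$.*

These results concern second moments only. We do not prove the Gaussian limit law conjectured in [BL1].

We pass from eigenvalues to lattice points with an error measured in mean square, and control the dual series by counting close frequencies. Both techniques are used in [Ble], and for the second see also [BL2], [Wig]. The new ingredient is the count itself, Lemma 4.2. It says that among the roughly $Q^2$ frequencies of size $Q$ there are only $O(\varepsilon^cQ^2)+o(Q^2)$ accidental pairs at distance at most $\varepsilon/Q$.

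This is a statement about rational points near a surface. Huang's theorem [Hua] bounds such a count by $Q^{2+o(1)}$, which exceeds the diagonal, and Smith [Smi] has recently proved lower bounds at this distance. Our upper bound uses the lattices which Beresnevich [Bs] attaches to a manifold, and separates their degenerations by rank as Eskin, Margulis and Mozes [EMM] do for quadratic forms. It then combines the determinant method [BP] with a linearization argument in the manner of Dani and Margulis [DM].

The paper is arranged as follows. Section 2 contains the Bohr–Sommerfeld description of the spectrum. In Section 3 we compute the Fourier transform of a thin annulus. In Section 4 we derive a general lattice-point theorem from three lemmas, two of which are proved in Section 5. In Section 6 we deduce Theorems 1.1–1.3 and the Corollary. The Appendix contains the proof of Lemma 4.2.

We write $e(x)=\exp(2\pi ix)$. The constants in $O$, $\ll$, $\asymp$ may depend on the surface or curve and on $\alpha$. The letter $c$ denotes small positive constants with the same dependence.

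## 2. Bohr–Sommerfeld Approximation

We need the following consequence of a theorem of Colin de Verdière [CdV]; see also [Ble, Section 2].

**Theorem CdV.** *The eigenvalues of $-\Delta$ for the metric (1.1), counted with multiplicity, can be labelled by the integers $j,l$ with $|l|\le j$ in such a way that*
$$
\lambda_{jl}=H(j+\tfrac12,\,l)^2+O(1). \tag{2.1}
$$

We also need to know that the curve $H=1$ is analytic up to its ends. Put
$$
u(I)=\frac1\pi\int_0^\pi a\bigl(\sqrt{1-I^2}\cos\theta\bigr)\,d\theta .
$$
Only the even part of $a$ contributes, so $u$ is positive, even and analytic near $[-1,1]$.

**Lemma 2.1.** *The function $g$ extends to an even analytic function near $[-1,1]$, and*
$$
g-Ig'=u,\qquad g''=-u'/I,\qquad \frac12\int_{-1}^1u\,dI=\frac{\operatorname{Vol}M}{4\pi}. \tag{2.2}
$$

*Proof.* For $0<I<1$, differentiation of (1.3) gives
$$
g'(I)=1-\frac I\pi\int_{x^2\le1-I^2}\frac{a(x)\,dx}{(1-x^2)\sqrt{1-I^2-x^2}} .
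$$
The first two identities follow. The right side vanishes when $a\equiv1$, and $(a(x)-1)/(1-x^2)$ is bounded. Hence $g'(0+)=0$. Since $g$ is even and $u'/I$ is even and analytic, $g$ is analytic. Finally, integrating first in $I$, we find $\int u\,dI=\int a\,dx=\operatorname{Vol}M/2\pi$. ∎

## 3. Fourier Transform of a Thin Annulus

Let $\gamma(t)$, $t\in J$, be an analytic plane curve with $\det(\gamma,\gamma')=1$. Then $\gamma''=-k\gamma$. We assume that $k(t)\ne0$, which means that the curvature does not vanish. The dual curve $\gamma^*=(\gamma_2',-\gamma_1')$ satisfies
$$
\gamma^*\cdot\gamma=1,\qquad\gamma^*\cdot\gamma'=0,\qquad\det(\gamma^*,\gamma^{*\prime})=k .
$$

We consider two cases.

- In the *closed case*, $J$ is a circle and $\gamma$ bounds a convex domain containing the origin. We put $J_1=J$.
- In the *arc case*, $J$ is a compact interval and $\gamma,\gamma^*$ have positive first coordinates. We fix a slightly larger compact interval $J_1$ near which all these assumptions still hold.

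For $r>0$ define $H(r\gamma(t))=r$ and $Y(r\gamma^*(t))=r$, and put
$$
S=\{r\gamma(t):r>0,\ t\in J\},\qquad S^*=\{r\gamma^*(t):r>0,\ t\in J_1\}.
$$
In the coordinates $x=H\gamma(t)$ and $\xi=Y\gamma^*(t)$ we have
$$
dx=H\,dH\,dt,\qquad d\xi=|k|\,Y\,dY\,dt,\qquad\nabla Y(\xi)=\gamma(t). \tag{3.1}
$$

Let $0<\delta\le1$. A *$\delta$-weight* is a smooth function $\chi:J_1\to[0,1]$ with $\int|\chi^{(j)}|\,dt\ll\delta^{1-j}$ for $1\le j\le4$, which in the arc case vanishes near the ends of $J_1$. For $\xi=Y\gamma^*(t)\in S^*$ put
$$
b(\xi)=\frac i{2\pi}\,e\Bigl(\frac{\operatorname{sgn}k}8\Bigr)\,\chi(t)\,|k(t)|^{-1/2}\,Y^{-3/2}.
$$

**Lemma 3.1.** *For $|\xi|\ge1$, $r\ge1$ and $0\le w\ll1$,*
$$
\int_r^{r+w}\!\!\int\chi(t)\,e(-\rho\,\xi\cdot\gamma(t))\,dt\,\rho\,d\rho
=\Psi(\xi)+\overline{\Psi(-\xi)}+O\bigl(\delta^{-2}r^{-1/2}|\xi|^{-3/2}\min(w,|\xi|^{-1})\bigr).
$$
*Here $\Psi(\xi)=b(\xi)\bigl[\rho^{1/2}e(-\rho Y(\xi))\bigr]_{\rho=r}^{\rho=r+w}$ for $\xi\in S^*$, and $\Psi(\xi)=0$ otherwise.*

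*Proof.* Insert a smooth cutoff to the set where $|\xi\cdot\gamma'(t)|\le c|\xi|$. On the complementary part, three integrations by parts bound the inner integral by $O(\delta^{-2}(\rho|\xi|)^{-3})$, which is acceptable.

What remains is supported on at most two short intervals, where $\xi\cdot\gamma\gg|\xi|$ or $-\xi\cdot\gamma\gg|\xi|$. The second reduces to the first by complex conjugation. Let $\zeta$ be the cutoff to the first interval. Write $\xi=Y\gamma^*(t_0)$, where $t_0$ may lie slightly outside $J_1$.

For any amplitude $v(t)$ with bounded derivatives we have
$$
\int\chi\zeta v\,e(-\rho\,\xi\cdot\gamma)\,dt=\frac{e(-\rho Y+\frac18\operatorname{sgn}k)}{(\rho|k(t_0)|Y)^{1/2}}\Bigl(\chi(t_0)v(t_0)+O\Bigl(\frac{1}{\delta^2\rho|\xi|}\Bigr)\Bigr). \tag{3.2}
$$
Indeed, the Morse lemma reduces the integral to
$$
\int F(s)\,e(\pm\lambda s^2/2)\,ds=\lambda^{-1/2}e(\pm\tfrac18)\int\hat F(\sigma)\,e(\mp\sigma^2/2\lambda)\,d\sigma,\qquad\lambda\asymp\rho|\xi| .
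$$
Here $|\hat F(\sigma)|\ll\min(|\sigma|^{-1},\delta^{-3}\sigma^{-4})$, so $\int\sigma^2|\hat F|\,d\sigma\ll\delta^{-2}$, which gives (3.2).

Write $s=\xi\cdot\gamma(t)$. A primitive in $\rho$ of $\rho\int\chi\zeta\,e(-\rho s)\,dt$ is
$$
P(\rho)=\int\chi\zeta\,e(-\rho s)\Bigl(\frac{i\rho}{2\pi s}+\frac1{4\pi^2s^2}\Bigr)dt .
$$
Apply (3.2) to both $P$ and $P'$. The difference $P(\rho)-b(\xi)\rho^{1/2}e(-\rho Y)$ is $O(\delta^{-2}\rho^{-1/2}|\xi|^{-5/2})$, and its derivative is $O(\delta^{-2}\rho^{-1/2}|\xi|^{-3/2})$. Its increment over $[r,r+w]$ therefore has the stated size. ∎

## 4. Variance in the Lattice-Point Problem

Let $A=|J|/2$ be the area of $\{x\in S:H(x)\le1\}$, and let
$$
N(E)=\#\{x\in(\mathbf Z^2+\alpha)\cap S:\ AH(x)^2\le E\}.
$$
We assume that the curve has no infinitesimal linear symmetry.

**Hypothesis N.** *There is no non-zero real $2\times2$ matrix $\Xi$ such that $\nabla Y(\xi)\cdot\Xi\xi\equiv0$.*

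Call $B\in GL_2(\mathbf R)$ a *symmetry* if $Y\circ B=Y$ near some point of $S^*\cap B^{-1}S^*$. This set is connected, so the identity then holds on all of it.

For a symmetry $B$ define $t_B$ by $B\gamma^*(t)=\gamma^*(t_B)$. By (3.1), $B^T\gamma(t_B)=\gamma(t)$. Differentiating these two relations and taking determinants, we obtain
$$
dt_B/dt=(\det B)^{-1},\qquad k(t_B)=(\det B)^2k(t). \tag{4.1}
$$

Let $\Lambda_B=\mathbf Z^2\cap B^{-1}\mathbf Z^2$. Put $d(B)=[\mathbf Z^2:\Lambda_B]^{-1}$ if $B$ is rational and $(n-Bn)\cdot\alpha\in\mathbf Z$ for all $n\in\Lambda_B$. Otherwise put $d(B)=0$. Define
$$
\kappa_\chi=\sum_B\frac{d(B)}{|\det B|\,|J|}\int\chi(t)\chi(t_B)\,dt,\qquad\kappa=\kappa_{\mathbf 1_J}. \tag{4.2}
$$
The sum is over all symmetries, and the integral is over those $t$ for which $t_B$ is defined. The identity matrix contributes 1 to $\kappa$.

Put $T=\sqrt X$ and $z=L/T$. We may assume that $X$ is large. For a function of $E$ we write
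$$
\|F\|^2=\frac1X\int_{X+s}^{2X+s}|F(E)|^2\,dE .
$$
The lemmas below are uniform in $|s|\le X/2$, and the theorem is uniform in $|s|\le X/4$.

**Theorem 4.1.** *Assume Hypothesis N. For $1\le L\le T$ we have $\|N(E+L)-N(E)-L\|^2\ll L$, and*
$$
\|N(E+L)-N(E)-L\|^2\sim\kappa L\qquad\text{as}\quad L\to\infty,\quad z\to0 .
$$
*If all symmetries are rational, the relative error is $O(L^{-c}+z^c)$.*

*Proof of Theorem 4.1.* The basic estimate is the following.

**Lemma 4.2** (close pairs). *There are finitely many symmetries. For $Q\gg1$ and $0<\varepsilon\le1$, let $P(Q,\varepsilon)$ be the number of pairs $n,n'\in\mathbf Z^2\cap S^*$ such that*
$$
Y(n),Y(n')\in[Q,4Q],\qquad|Y(n)-Y(n')|\le\varepsilon/Q,
$$
*and $n'\ne Bn$ for every symmetry $B$. Then*
$$
P(Q,\varepsilon)\ll Q^2\bigl(\varepsilon^c+\eta(Q)\bigr),
$$
*where $\eta(Q)$ decreases to zero. If all symmetries are rational, one can take $\eta(Q)=Q^{-c}$.*

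Put $R=\sqrt{E/A}$ and $R+w=\sqrt{(E+L)/A}$, so that $R\asymp T$ and $w\asymp z$. Let $D_\chi(E)$ be the sum of $\chi(t)$ over the points $x=H\gamma(t)$ of $\mathbf Z^2+\alpha$ with $R<H\le R+w$.

Fix an even function $\phi\in C_0^\infty(-1,1)$ with $\phi\ge0$ and $\int\phi=1$. Let $\tilde D_\chi(E)$ be obtained from $D_\chi(E)$ by shifting both radii by $\sigma/T$ and averaging with respect to $\phi(\sigma)\,d\sigma$.

**Lemma 4.3** (trace formula). *For a $\delta$-weight $\chi$,*
$$
\tilde D_\chi(E)=\frac L{|J|}\int\chi\,dt+2\operatorname{Re}Z_\chi(E)+O\Bigl(1+\frac{\sqrt L}{\delta^2T}\Bigr),
$$
*where*
$$
Z_\chi(E)=R^{1/2}\sum_{n\in\mathbf Z^2\cap S^*}e(n\cdot\alpha)\,b(n)\,\hat\phi\Bigl(\frac{Y(n)}T\Bigr)\,e(-RY(n))\bigl(e(-wY(n))-1\bigr).
$$

**Lemma 4.4** (diagonal approximation). *Uniformly in $\delta$ and in the $\delta$-weight $\chi$,*
$$
\|2\operatorname{Re}Z_\chi\|^2=L\bigl(\kappa_\chi+O(\Theta)\bigr),\qquad\Theta=L^{-c}+z^{1/2}+\eta(z^{-1/2}).
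$$

Lemmas 4.3 and 4.4 are proved in Section 5, and Lemma 4.2 in the Appendix.

*End of the proof of Theorem 4.1.* Fix a 1-weight $\chi_1$ which equals 1 near $J$. For a constant $C$, let $n_C(E)$ be the sum of $\chi_1$ over the points with $|AH(x)^2-E|\le C$. It is bounded by $\tilde D_{\chi_1}$ for a window of bounded length. Hence Lemmas 4.3 and 4.4 give
$$
\|n_C\|\ll_C1 . \tag{4.3}
$$
If $\chi\le\chi_1$, then $|D_\chi(E)-\tilde D_\chi(E)|\le n_C(E)+n_C(E+L)$ for a suitable $C$. Thus $\|D_\chi-\tilde D_\chi\|\ll1$. In the closed case the theorem follows on taking $\chi=1$ and $\delta=1$.

In the arc case put $\delta=cL^{-1/2}z^{1/4}$, so that
$$
\delta L\ll z^{1/4}\sqrt L,\qquad\delta^{-2}T^{-1}\ll z^{1/2}.
$$
Choose $\delta$-weights $\chi^-\le\mathbf 1_J\le\chi^+\le\chi_1$ such that $\chi^0=\chi^+-\chi^-$ is supported on two intervals of length $O(\delta)$. Then
$$
0\le N(E+L)-N(E)-D_{\chi^-}(E)\le D_{\chi^0}(E).
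$$
By (4.1), $\kappa_{\chi^-}=\kappa+O(\delta)$ and $\kappa_{\chi^0}=O(\delta)$. Lemmas 4.3 and 4.4 now give
$$
\|D_{\chi^-}-L\|=\sqrt{\kappa L}+O(\sqrt{\Theta L}),\qquad\|D_{\chi^0}\|\ll\sqrt{\Theta L}.
$$
The triangle inequality completes the proof. ∎

## 5. Proofs of the Lemmas

*Proof of Lemma 4.3.* The quantity $\tilde D_\chi$ is the sum over $\mathbf Z^2+\alpha$ of a smooth function with compact support, so the Poisson formula applies. Since $\phi$ is even, the zero frequency gives exactly $L|J|^{-1}\int\chi$.

To the other frequencies we apply Lemma 3.1 with $r=R+\sigma/T$. The errors add up to
$$
O\Bigl(\delta^{-2}T^{-1/2}\sum_{n\ne0}|n|^{-3/2}\min(z,|n|^{-1})\Bigr)=O(\delta^{-2}T^{-1/2}z^{1/2})=O(\delta^{-2}T^{-1}\sqrt L).
$$
In the main terms we replace $\rho^{1/2}$ by $R^{1/2}$. The difference and its derivatives in $\sigma$ are $O(zT^{-1/2})$. After two integrations by parts in $\sigma$, the cost is
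$$
\ll zT^{-1/2}\sum_{n\ne0}|n|^{-3/2}(1+|n|/T)^{-2}\ll1 .
$$
The average in $\sigma$ now produces the factor $\hat\phi(Y(n)/T)$. ∎

*Proof of Lemma 4.4.* We may assume that $\eta(Q)\ge1/Q$. Divide $[Q,4Q]$ into intervals of length $1/Q$, and count the values $Y(n)$ in each. By Lemma 4.2 the sum of the squares of these counts is $O(Q^2)$. Hence, for $\varepsilon\ge1$,
$$
\#\{(n,n'):\ Y(n),Y(n')\in[Q,4Q],\ |Y(n)-Y(n')|\le\varepsilon/Q\}\ll\varepsilon Q^2. \tag{5.1}
$$

Let $K=L^{1/10}$. Write $Z_\chi=Z_1+Z_2$, where $Z_1$ contains the terms with $Y(n)\le K/z$.

In $Z_2$ we treat the exponentials $e(-RY(n))$ and $e(-(R+w)Y(n))$ separately, using $R$ or $R+w$ as the variable of integration. A majorant with compactly supported Fourier transform gives
$$
\frac1T\int_{|r|\ll T}\Bigl|\sum_nc_ne(-rY(n))\Bigr|^2dr\ll\sum_{|Y(n)-Y(n')|\le1/T}|c_nc_{n'}| .
$$
By (5.1), the part of $Z_2$ with $Q\le Y(n)<2Q$ has squared norm
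$$
\ll T\,Q^{-3}(1+Q/T)^{-2}\cdot Q^2(1+Q/T)\ll T/Q .
$$
Summing over dyadic $Q$, we get $\|Z_2\|\ll\sqrt{L/K}$.

For $Z_1$ we replace the indicator function of the interval of integration by a smooth majorant or minorant $W$, supported in $[X/4,4X]$. We choose it so that $X^{-1}\int W=1+O(1/K)$ and $W^{(j)}\ll(K/X)^j$. Expand
$$
(2\operatorname{Re}Z_1)^2=2|Z_1|^2+2\operatorname{Re}Z_1^2
$$
and integrate by parts three times in $R$. We have $d^jw/dR^j\ll zT^{-j}$ and $zY(n)\le K$. Writing $Y=Y(n)$ and $Y'=Y(n')$, we find that the pair $(n,n')$ contributes
$$
\ll T\,\frac{\min(1,zY)\min(1,zY')}{(YY')^{3/2}}\Bigl(1+\frac TK\,|Y\mp Y'|\Bigr)^{-3}. \tag{5.2}
$$
The upper sign refers to $|Z_1|^2$ and the lower one to $Z_1^2$. The terms of $Z_1^2$, and the terms with $Y'/Y\notin[\frac12,2]$, add up to $O(K^3T^{-2})=O(1)$.

Consider next the pairs with $Y,Y'\in[Q,4Q]$ which are not related by a symmetry. Since $KQ/T\le K^2/L=L^{-4/5}$, Lemma 4.2 and (5.1), (5.2) bound their contribution by
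$$
\frac T{Q^3}\min(1,zQ)^2\sum_{j\ge0}2^{-3j}P(Q,2^jL^{-4/5})\ll\frac TQ\min(1,zQ)^2\bigl(L^{-c}+\eta(Q)\bigr).
$$
We sum over dyadic $Q$, separating $Q\le z^{-1/2}$ from the rest, and obtain $O(L\Theta)$.

The vectors $n$ for which $Bn=B'n$ with $B\ne B'$, or for which $Bn\in\mathbf Z^2$ with $B$ irrational, lie on finitely many lines. They give $O(Q)$ pairs in each dyadic range, so the same bound covers them.

There remain the pairs $(n,Bn)$ with $B$ a rational symmetry and $n\in\Lambda_B$. At a cost of $O(L/K)$ we replace $\hat\phi$ by 1 and then drop the condition $Y\le K/z$. By (4.1), the contribution of $B$ becomes
$$
\frac2X\int W(E)\,R\sum_{0\ne n\in\Lambda_B}e\bigl((n-Bn)\cdot\alpha\bigr)F(n)\,dE,\qquad
F(\xi)=\frac{\chi(t)\chi(t_B)\sin^2\pi wY}{\pi^2|\det B|\,|k(t)|\,Y^3},
$$
where $F=0$ outside $S^*\cap B^{-1}S^*$.

Tile the plane by fundamental parallelograms of $\Lambda_B$. Since $\chi$ has bounded variation, the oscillations of $F$ over the tiles meeting $\{|\xi|=j\}$, for large $j$, add up to $O(\min(z^2/j,\,z/j^2))$. The sum of this over $j$ is $O(z^2\log(2/z))$. A bounded neighborhood of the origin contributes $O(z^2)$ to both the sum and the integral of $F$.

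If the character $e((n-Bn)\cdot\alpha)$ is trivial on $\Lambda_B$, we compare the sum with the integral. Otherwise we compare it with its translate by a vector on which the character is not 1. In both cases the inner sum equals $d(B)\int F+O(z^2\log(2/z))$. By (3.1),
$$
\int F\,d\xi=\frac w{2|\det B|}\int\chi(t)\chi(t_B)\,dt .
$$
Since $Rw=L/|J|+O(z^2)$, summation over $B$ gives $L(\kappa_\chi+O(\Theta))$. ∎

## 6. Ovals, Surfaces of Revolution and Ellipsoids

*Proof of Theorem 1.3.* We are in the closed case, and $Y$ is the support function of $\Omega$. If Hypothesis N fails, then $Y$ is invariant under a non-trivial group $\exp(s\Xi)$. This group is bounded, so it is conjugate to the group of rotations. Then $\Omega$ is a centered ellipse, contrary to assumption. Hence Theorem 4.1 applies.

The symmetries are the matrices $B=h^T$, $h\in G$. They satisfy $|\det B|=1$, so $\kappa=\sum d(B)$.

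If $h$ is irrational, the set in (1.7) lies on a line and has density zero. If $h$ is rational, the set is non-empty exactly when $\alpha-h\alpha$ belongs to $\mathbf Z^2+h\mathbf Z^2$, which is the lattice dual to $\Lambda_B$. It is then a coset of a sublattice of index $[\mathbf Z^2+h\mathbf Z^2:\mathbf Z^2]=[\mathbf Z^2:\Lambda_B]$. In all cases its density is $d(B)$. ∎

*Proof of Theorem 1.2.* Take $\gamma=(g(I),I)$ with $|I|\le1$, the parameter $dt=u\,dI$, and $\alpha=(\frac12,0)$. By Lemma 2.1,
$$
\det(\gamma,d\gamma/dt)=1,\qquad k=-g''/u^3,\qquad\gamma^*=(1,-g')/u,\qquad A=\operatorname{Vol}M/4\pi .
$$
By TH we are in the arc case.

Suppose that $\gamma\cdot\Xi\gamma^*\equiv0$. The even and odd parts of this identity in $I$ are
$$
\Xi_{11}\,g=\Xi_{22}\,Ig',\qquad\Xi_{12}\,gg'=\Xi_{21}\,I .
$$
The first gives $\Xi_{11}=\Xi_{22}=0$, because $g(0)>0$ and $g''\ne0$. If $\Xi_{12}\ne0$, the second gives $g^2-(\Xi_{21}/\Xi_{12})I^2=g(0)^2$, contrary to NQ. So $\Xi=0$, and Hypothesis N holds.

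The reflection $\operatorname{diag}(1,-1)$ contributes 1 to (4.2), so $\kappa\ge2$. By (2.1), the spectral counting function differs from the lattice counting function by at most $n_C(E)$ for some $C$. By (4.3) this difference has bounded norm. Thus all conclusions of Theorem 4.1 hold for the spectrum. ∎

*Proof of Theorem 1.1.* For the ellipsoid, (2.2) gives
$$
g''(I)=-\frac\mu\pi\int_0^\pi\frac{\cos^2\theta\,d\theta}{\sqrt{(1+\mu)\sin^2\theta+(1+\mu I^2)\cos^2\theta}} . \tag{6.1}
$$
So TH holds, and $\gamma$ extends to the analytic curve $\Gamma=\{(g(I),I):1+\mu I^2>0\}$. The ends of $\Gamma$ behave as follows.

If $\mu<0$, put $I_0=|\mu|^{-1/2}$. As $I\to\pm I_0$, $g''$ tends to $+\infty$ at a logarithmic rate. Thus $\Gamma$ has two endpoints $(g(I_0),\pm I_0)$, at which its curvature becomes infinite. By convexity $g(I_0)>0$.

If $\mu>0$, then $|I|g''(I)\to-2\sqrt\mu/\pi$ as $|I|\to\infty$, so $g(I)/|I|\to-\infty$. Both ends of $\Gamma$ go to infinity in the direction $(-1,0)$.

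Let $h\in GL_2(\mathbf R)$ map some arc of $\Gamma$ onto an arc of $\Gamma$. The set of points of $\Gamma$ near which $\Gamma$ and $h\Gamma$ coincide is open and non-empty. It is also closed in $\Gamma$. Indeed, near a limit point the position and the curvature stay bounded, so the limit point lies on $h\Gamma$, and analyticity applies. The same holds with the two curves interchanged, so $h\Gamma=\Gamma$.

If $\mu<0$, then $h$ permutes the two endpoints, which are linearly independent. If $\mu>0$, then $h$ preserves the first axis, so $g(h_{22}I)=h_{11}g(I)+h_{12}I$, and we compare the Taylor coefficients of orders $0,1,2$ at $I=0$. In both cases $h=\operatorname{diag}(1,\pm1)$.

A quadratic form $H^2$ would give infinitely many such $h$, so NQ holds. There are exactly two symmetries, both rational. Hence $\kappa=2$, and the preceding proof gives (1.6). ∎

*Proof of the Corollary.* The squared distance in $L^2[0,1]$ from a real function $F$ to the affine functions equals
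$$
\frac12\int_0^1\!\!\int_0^1\bigl(1+12(\sigma-\tfrac12)(\sigma'-\tfrac12)\bigr)\bigl(F(\sigma)-F(\sigma')\bigr)^2\,d\sigma\,d\sigma' .
$$
Take $F(\sigma)=N(E+L\sigma)-L\sigma$ and average over $E$. By Theorem 4.1 and (4.3), the average of $(F(\sigma)-F(\sigma'))^2/L$ is bounded and tends to $\kappa|\sigma-\sigma'|$. With this limit in place of the square, the displayed expression equals $\frac\kappa2(\frac13-\frac15)=\kappa/15$. ∎

## Appendix. Proof of Lemma 4.2

Apart from $Y$, $S^*$, $\gamma$, $\gamma^*$, $Q$ and $\varepsilon$, the notation of this Appendix is independent of the preceding sections. We may assume that $Q$ is large.

The pairs to be counted are points of $\mathbf Z^4$ close to the cone $\mathcal C=\{(\xi,\xi'):Y(\xi)=Y(\xi')\}$. By compactness it suffices to work near one ray of $\mathcal C\cap(S^*\times S^*)$. After a permutation and a change of signs of the coordinates, we write vectors as $v=(q,a,b)\in\mathbf R\times\mathbf R^2\times\mathbf R$, and near this ray $\mathcal C$ is given by
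$$
G(v):=b-qf(a/q)=0,\qquad q>0 .
$$
Here $f$ is analytic near a small closed disc $U_0$ of radius $100r_0$, whose center corresponds to the ray. Let $U$ be the concentric disc of radius $r_0$.

A two-dimensional subspace is called *null* if it lies in $\mathcal C$ near one of its vectors of the form $(1,\omega,f(\omega))$, $\omega\in U_0$.

**Lemma A.1.** *If $r_0$ is small enough, the following hold.*

*(a) $\det D^2f\ne0$, and $\nabla f$ is bi-Lipschitz on $U_0$.*

*(b) No non-zero quadratic form vanishes on an open part of $\mathcal C$.*

*(c) There are finitely many null planes $\Pi_i$, and they are graphs of symmetries. Suppose that an affine function $\ell$ satisfies $|\ell-f|\le\sigma$ on a segment of length $r_0$ in $U_0$, with $\sigma$ small. Then the plane spanned by the vectors $(1,\omega,\ell(\omega))$, for $\omega$ in the segment, is within $O(\sigma)$ of some $\Pi_i$.*

*Proof.* (a) The Hessian of $Y(\xi)-Y(\xi')$ has rank two. Its kernel is spanned by $(\xi,0)$ and $(0,\xi')$, and is not tangent to $\mathcal C$. So its restriction to the tangent space still has rank two, which means that $\det D^2f\ne0$.

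(b) Suppose that $P_1(\xi)+P_2(\xi,\xi')+P_3(\xi')$ is such a form, with $P_2$ bilinear. Put $\xi=\gamma^*(s)$ and $\xi'=\gamma^*(t)$, and apply $\partial_s\partial_t$. The tangents of $\gamma^*$ span the plane, so $P_2=0$. Then $P_1(\gamma^*(s))=-P_3(\gamma^*(t))$ is a non-zero constant. Thus $Y^2$ is a quadratic form, which contradicts Hypothesis N.

(c) Suppose that the projection of a null plane to $\xi$ has rank one. Then $Y(\xi)$, and hence $Y(\xi')$, is locally linear on the plane. So the projection to $\xi'$ also has rank one. The plane is then a product of two lines, which cannot be null. The same applies with $\xi,\xi'$ interchanged. Therefore a null plane is the graph of an invertible matrix $B$.

A nearby plane is the graph of $(1+\Xi)B$, and on it
$$
Y(\xi')-Y(\xi)=\nabla Y(B\xi)\cdot\Xi B\xi+O(|\Xi|^2).
$$
By Hypothesis N and analyticity, the supremum of the absolute value of this expression over any fixed arc of unit vectors $\xi$ is $\gg|\Xi|$ for small $\Xi$. So null planes are isolated. By analyticity they form a compact set, hence a finite one. After shrinking $U_0$ they all contain the central ray, so they are graphs of symmetries.

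Finally, any sequence of segments and functions $\ell$ with $\sigma\to0$ has a subsequence whose planes converge to a null plane. Along it the last estimate gives $|\Xi|\ll\sigma$. ∎

The graph of every symmetry is null for one of finitely many such neighborhoods. This proves the first assertion of Lemma 4.2.

Let $\mathcal V$ be the finite-dimensional space of polynomials of degree at most 8 in $\omega$, $f$, $\nabla f$ and $D^2f$.

**Lemma A.2.** *There is $m\ge2$ such that the following hold uniformly for $u\in\mathcal V$, segments $I\subset U_0$ and convex sets $E\subset U_0$.*

*(a) $|I|\sup_I|u'|\ll\sup_I|u|$, where $u'$ is the derivative along $I$.*

*(b) $\sup_{\lambda I}|u|\ll\lambda^m\sup_I|u|$, if $\lambda\ge1$ and the concentric segment $\lambda I$ lies in $U_0$.*

*(c) Either $u$ vanishes on $I$, or it has $O(1)$ zeros there.*

*(d) $|\{\omega\in E:|u(\omega)|<\sigma\sup_E|u|\}|\ll\sigma^{1/m}|E|$ for $\sigma>0$.*

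*Proof.* We use the standard Noetherian argument. Let $\partial$ be the derivative in a unit direction. Regard $\partial^ju(\omega)$ as an analytic function of $u$, $\omega$ and the direction. Rings of analytic germs are Noetherian, so locally some $\partial^{j}u$ is a combination of the lower derivatives with analytic coefficients. The same then holds for all higher derivatives. By compactness there is $m$ with
$$
|\partial^{m+1}u|\ll\sum_{j\le m}|\partial^ju|\qquad\text{on }U_0 .
$$

Rescale $I$ to unit length, which preserves this inequality. By Gronwall's lemma, $\max_{j\le m}|u^{(j)}|$ is comparable to one number $M_I$ at all points of $I$. If $M_I\ne0$, then $I$ splits into $O(1)$ intervals, on each of which some derivative of order at most $m$ is $\gg M_I$ in absolute value.

Rolle's theorem gives (c). The usual sublevel estimate shows that $|u|\le\sigma M_I$ on a proportion $O(\sigma^{1/m})$ of $I$. In particular $\sup_I|u|\asymp M_I$. This gives (a), and also (b), since $M_{\lambda I}\ll\lambda^mM_I$. For (d) we use polar coordinates about a point of the closure of $E$ where $|u|$ is largest. ∎

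For $\omega\in U_0$ and $V\ge1$ define
$$
y=a-q\omega,\qquad z=b-qf(\omega)-\nabla f(\omega)\cdot y,\qquad M_{\omega,V}\,v=(Vz,\ y,\ q/V).
$$
The matrix $M_{\omega,V}$ has determinant $\pm1$. We have $\nabla_\omega z=-D^2f(\omega)\,y$, and therefore
$$
\|M_{\omega',V}M_{\omega,V}^{-1}\|\ll(1+V|\omega-\omega'|)^2,\qquad\|(M_{\omega,V/D}M_{\omega,V}^{-1})^{\pm1}\|=D\quad(D\ge1). \tag{A.1}
$$
The second matrix also changes two-dimensional volumes by a factor of at most $D$.

Let $\lambda_1\le\dots\le\lambda_4$ be the successive minima of the lattice $M_{\omega,V}\mathbf Z^4$. Put
$$
\beta(\omega,V)=\max(\lambda_1^{-1},\lambda_4),\qquad\nu(\omega,V)=\max\bigl(\beta,(\lambda_1\lambda_2)^{-1}\bigr).
$$
By the theorems of Minkowski and Mahler, $\lambda_1\lambda_2\lambda_3\lambda_4\asymp1$, and the minima of the dual lattice are comparable to $\lambda_4^{-1},\dots,\lambda_1^{-1}$. Each of the two lattices has $\asymp\nu$ points in a ball of fixed radius about the origin. Counting first the choices of $q$, we see that $\nu(\omega,V)\ll V$. By (A.1), $\beta$ and $\nu$ change by bounded factors when $\omega$ moves by $O(1/V)$.

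**Lemma A.3.** *Let $E$ be a solid ellipse whose concentric dilate $81E$ lies in $U_0$, and let $\omega_0\in E$. Then $\beta(\omega,V)\ll\beta(\omega_0,V)$ on at least half of $E$.*

*Proof.* We use Kleinbock's form [Kle, Theorem 2.2] of the non-divergence theorem of [KM]. Let $E$ be a disc, let $M:81E\to GL_4(\mathbf R)$ be continuous, and let $0<\varrho\le1$. Assume that for each non-zero primitive subgroup $\Gamma\subset\mathbf Z^4$, the covolume of $M(\omega)\Gamma$ satisfies the inequality of Lemma A.2(d) on all discs in $81E$, with a uniform constant. Assume also that its supremum on $E$ is at least $\varrho^{\operatorname{rank}\Gamma}$. The theorem states that
$$
|\{\omega\in E:\lambda_1(M(\omega)\mathbf Z^4)<\sigma\varrho\}|\ll\sigma^{1/m}|E|,\qquad0<\sigma\le1 .
$$

Our covolumes are norms of vectors with components in $\mathcal V$. So the first assumption holds after an affine change of variable which turns $E$ into a disc. The second holds with $\varrho=c/\beta(\omega_0,V)$, by Minkowski's theorem at $\omega_0$. We apply the theorem to the lattice and to its dual, with $\sigma$ a small constant. ∎

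Let $U(V)$ be the disc concentric with $U$ of radius $r_0(1+V^{-1/(30m)})$. These discs decrease as $V$ grows. Define
$$
\Phi(Q)=\sup_{1\le V\le Q}\int_{U(V)}\nu(\omega,V)\,d\omega .
$$
This is finite for each $Q$. Our first aim is to prove that it is bounded.

**Lemma A.4** (short vectors). *For large $K$,*
$$
|\{\omega\in U(Q):\beta(\omega,Q)\ge K\}|\ll K^{-2}\Phi(Q).
$$

*Proof.* The vectors of the dual lattice are indexed by $(n_0,n,q)\in\mathbf Z\times\mathbf Z^2\times\mathbf Z$. They have the form $(q/Q,\,y,\,Qz)$, where now $z=n_0+n\cdot\omega+qf(\omega)$ and $y=\nabla z$. For both the lattice and its dual, Lemma A.1(a) gives
$$
|\nabla z|\asymp|y|,\qquad|y(\omega)-y(\omega')|\asymp|q|\,|\omega-\omega'| .
$$

If $\beta\ge K$, one of the two lattices has a non-zero vector with
$$
|q|\ll Q/K,\qquad|y|\ll1/K,\qquad|z|\ll1/(KQ). \tag{A.2}
$$
Since $K$ is large, $q\ne0$. Let $V\le|q|<2V$, where $V$ is a power of 2.

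For a fixed vector, (A.2) confines $\omega$ to a disc of radius $\asymp1/(KV)$. On this disc $\sup|y|\gg1/K$, so $\sup|z|\gg1/(K^2V)$ by Lemma A.2(a). By Lemma A.2(d), the set where (A.2) holds has area
$$
\ll(KV)^{-2}(KV/Q)^{1/m}. \tag{A.3}
$$

If this set meets $U(Q)$, the same integer vector has bounded length at scale $V$ on a part of $U(V)$ of area $\gg V^{-2}$. Hence there are $O(V^2\Phi(Q))$ such vectors. It remains to sum over $V\ll Q/K$. ∎

Fix a large constant $C_0$. For $v=(q,a,b)\in\mathbf Z^4$ put $\omega_v=a/q$. We call $v$ a *solution at scale $Q$* if
$$
Q\le q\le2Q,\qquad\operatorname{dist}(\omega_v,U(Q))\le1/Q,\qquad|G(v)|\le C_0/Q .
$$
For a solution, the vector $M_{\omega_v,Q}\,v=(QG(v),0,q/Q)$ is bounded.

Divide the $\omega$-plane into squares of side $1/Q$, which we call *cells*. We say that $v$ lies in the cell containing $\omega_v$. By (A.1), a cell containing the point $\omega$ contains $O(\nu(\omega,Q))$ solutions.

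The *height* of a rational plane $\Pi$ is the covolume of $\Pi\cap\mathbf Z^4$. A solution is *exceptional* if it lies in a rational plane of height at most $Q$ which is within $Q^{-1.8}$ of some $\Pi_i$.

**Lemma A.5** (exceptional solutions). *The number of exceptional solutions is $O(Q^2)$. The number of those outside the planes $\Pi_i$ is $o(Q^2)$, and it is $O(Q^{1.95})$ if all the $\Pi_i$ are rational.*

*Proof.* Distinct rational planes of height at most $h$ are at distance $\gg h^{-2}$. The Grassmannian has dimension four, so $O(Q^{0.8})$ planes are involved.

A plane of height $h\le Q$ contains $O(Q^2/h)$ solutions. Thus the planes with $h\ge Q^{0.85}$ contribute $O(Q^{1.95})$.

Near each $\Pi_i$ there is at most one plane with $h<Q^{0.85}$. If $\Pi_i$ is rational, this plane is $\Pi_i$ itself. Otherwise its height tends to infinity with $Q$. ∎

The next lemma is the central step. A plane which carries many solutions without being almost null must carry disproportionately many points at a smaller scale.

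**Lemma A.6** (crowded cells). *For large $K$ and $Q$, the number of non-exceptional solutions with $\nu(\omega_v,Q)\ge K$ is $O(K^{-c}Q^2\Phi(Q))$.*

*Proof.* By dyadic summation it suffices to treat $K\le\nu(\omega_v,Q)<2K$. Then $K\ll Q$, and each cell involved contains $O(K)$ solutions. By Lemma A.4, the solutions with $\beta(\omega_v,Q)\ge K^{3/5}$ occupy $O(K^{-6/5}Q^2\Phi(Q))$ cells, which is acceptable.

For the other solutions, $\lambda_1\lambda_2\asymp1/K$ and $\lambda_3\gg K^{2/5}$. Hence $v$ lies in the rational plane $\Pi$ spanned by the vectors which realize $\lambda_1$ and $\lambda_2$. We assign $v$ to $\Pi$. Let $d_\Pi(\omega,V)$ be the covolume of $M_{\omega,V}(\Pi\cap\mathbf Z^4)$. Then $d_\Pi(\omega_v,Q)\ll1/K$, so the height of $\Pi$ is $O(Q/K)$, and thus at most $Q$.

Let $n_\Pi$ be the number of cells containing solutions assigned to $\Pi$. Put $D=K^{1/20}$ and $Q'=Q/D$. We claim that there is a set $T_\Pi\subset U(Q')$ with
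$$
|T_\Pi|\gg D^{1+1/m}\,n_\Pi\,Q^{-2}, \tag{A.4}
$$
on which
$$
d_\Pi(\omega,Q')\ll D/K,\qquad\beta(\omega,Q')\ll DK^{3/5}. \tag{A.5}
$$

If $n_\Pi\le D^{1/2}$, take the part of $U(Q')$ within $2/Q'$ of one of the points $\omega_v$, and use (A.1).

Suppose that $n_\Pi>D^{1/2}$. The points $\omega_v$ then lie on a line $\omega(\tau)=\omega_0+\tau\mathbf e$ with $|\mathbf e|=1$, and $\Pi$ is spanned by the vectors $(1,\omega(\tau),b_0+b_1\tau)$. Put
$$
\psi(\tau)=b_0+b_1\tau-f(\omega(\tau)).
$$
Each solution gives a point of the set $\{|\psi|\le C_0Q^{-2}\}$. By Lemma A.2(c) this set has $O(1)$ components. So it contains an interval $I$ whose ends come from solutions assigned to $\Pi$, with $|I|\gg n_\Pi/Q$ and $|I|\ge1/Q$.

If $|I|>Q^{-1/(10m)}$, then Lemma A.2(b) gives $|\psi|\ll Q^{-1.9}$ on a segment of length $r_0$. By Lemma A.1(c) our solutions would be exceptional. Hence $|I|\le Q^{-1/(10m)}$.

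The concentric interval $I'=D^{1/m}I$ thus has length $O(Q^{-1/(20m)})$. By Lemma A.2(a),(b),
$$
|\psi|\ll DQ^{-2},\qquad|\psi'|\ll D/Q\qquad\text{on }I' .
$$
The matrix $M_{\omega(\tau),V}$ maps $(1,\omega(\tau),b_0+b_1\tau)$ to $(V\psi,0,1/V)$, and $(0,\mathbf e,b_1)$ to $(V\psi',\mathbf e,0)$. Therefore
$$
d_\Pi(\omega(\tau),V)=h_\Pi\bigl(V^2\psi^2+\psi'^2+V^{-2}\bigr)^{1/2},
$$
where $h_\Pi$ does not depend on $\tau$ or $V$. At an end of $I$, with $V=Q$, this gives $h_\Pi\ll Q/K$. Consequently $d_\Pi(\omega(\tau),Q')\ll D/K$ on $I'$.

Let $E$ be the solid ellipse with the same center as $\omega(I')$, with semi-axis $|I'|/2+1/Q'$ along the line and $1/Q'$ across it. By (A.1), the first bound in (A.5) holds on $E$. The area of $E$ is $\gg|I'|/Q'$, as required in (A.4). Also $E\subset U(Q')$, because $E$ is within $O(Q^{-1/(20m)})$ of $U(Q)$, while the radii of these two discs differ by $\gg Q^{-1/(30m)}$.

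Finally, $E$ contains a point $\omega_v$, where $\beta(\omega_v,Q')\le DK^{3/5}$. By Lemma A.3 the second bound in (A.5) holds on half of $E$. This proves the claim.

The sets $T_\Pi$ are disjoint. Indeed, suppose that two distinct planes have covolume at most $d$ in one lattice. Each has a basis of vectors of length $O(d\beta)$. So $\lambda_3\ll d\beta$, and
$$
1\asymp\lambda_1\lambda_2\cdot\lambda_3\cdot\lambda_4\ll(d\beta)^2 .
$$
But (A.5) gives $d\beta\ll K^{-3/10}$, a contradiction.

On $T_\Pi$ we have $\nu(\omega,Q')\gg K/D$. By (A.4),
$$
K\sum_\Pi n_\Pi\ll D^{-1/m}Q^2\int_{U(Q')}\nu(\omega,Q')\,d\omega\le D^{-1/m}Q^2\Phi(Q).
$$
The left side bounds the number of remaining solutions, up to a constant. ∎

**Lemma A.7.** *The function $\Phi$ is bounded, and there are $O(Q^2)$ solutions at scale $Q$.*

*Proof.* Let $\mathcal N(V)$ be the number of solutions at scale $V$. By Lemmas A.5 and A.6, for every large $K$ and all $V\ge V_0$,
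$$
\mathcal N(V)\ll V^2\bigl(K+K^{-c}\Phi(V)\bigr). \tag{A.6}
$$

Now $\nu(\omega,Q)$ is comparable to the number of $v\in\mathbf Z^4$ with $|M_{\omega,Q}\,v|\le1$. Only $O(1)$ of these have $|q|<V_0$.

Suppose that $V\le|q|<2V$ with $V_0\le V\le Q$, and that $\omega\in U(Q)$. Then $|\omega_v-\omega|\le1/V$ and $G(v)=z+O(|y|^2/V)=O(1/V)$. So one of $\pm v$ is a solution at scale $V$. For a fixed $v$, the argument which gave (A.3), now with $K=1$, shows that the set of such $\omega$ has area $O(V^{-2}(V/Q)^{1/m})$.

Summing over dyadic $V$ and using (A.6), we obtain
$$
\Phi(Q)\le C\bigl(K+K^{-c}\Phi(Q)\bigr),
$$
with $C$ independent of $K$ and $Q$. Choose $K$ so that $CK^{-c}\le\frac12$. Both assertions follow. ∎

*End of the proof of Lemma 4.2.* We split the range of $q$ into $O(1)$ dyadic intervals. It then suffices to count the solutions with
$$
\omega_v\in U,\qquad|G(v)|\le C_0\varepsilon/Q, \tag{A.7}
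$$
which lie outside the planes $\Pi_i$. Lemma A.5 accounts for the exceptional ones. By Lemma A.7 we may assume that $\varepsilon$ is small, and by monotonicity that $\varepsilon\ge Q^{-1/2}$.

Write $\varepsilon=K^{-N}$, where $N$ is a large constant. The exponents in $K^{O(1)}$ below do not depend on $N$. By Lemmas A.6 and A.7, there are $O(K^{-c}Q^2)$ non-exceptional solutions with $\nu(\omega_v,Q)\ge K$. We call a solution *close* if it satisfies (A.7) and $\nu(\omega_v,Q)<K$. A cell contains $O(K)$ close solutions. So the lemma will follow once we show that close solutions occupy $O(Q^2K^{-2})$ cells.

Write $M_{\omega,Q}\,v=(\zeta,y,p)$. For a quadratic form $P$ on $\mathbf R^4$, let $\|P\|_\omega$ be the largest absolute value of its coefficients in these coordinates. Consider the form
$$
F_\omega(v)=p\zeta-\tfrac12\,y\cdot D^2f(\omega)\,y .
$$
It satisfies $\|F_\omega\|_\omega\asymp|\det F_\omega|\asymp1$. Since $p\zeta=qz$, differentiation gives
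$$
\partial F_\omega(v)/\partial\omega_i=-\tfrac12\,y\cdot\partial_iD^2f(\omega)\,y .
$$
Put $\rho=\lceil K^8\rceil$. For $|\omega-\omega'|\le2\rho/Q$ it follows that
$$
\|F_\omega-F_{\omega'}\|_\omega\ll\rho^3/Q\ll\varepsilon . \tag{A.8}
$$

Group the cells into square *blocks* of side $\rho/Q$. Take a block containing a close solution, and let $\omega_0$ be the point $\omega_v$ of that solution. Every close solution has $F_{\omega_v}(v)=qG(v)=O(\varepsilon)$. By (A.1) and (A.8), all close solutions in the block satisfy
$$
|M_{\omega_0,Q}\,v|\ll\rho^2,\qquad F_{\omega_0}(v)=O(\varepsilon). \tag{A.9}
$$
Since $\beta(\omega_0,Q)\le K$, they have integer coordinates of size $K^{O(1)}$ in a reduced basis of $M_{\omega_0,Q}\mathbf Z^4$.

Let $\mathcal W$ be the space of quadratic forms vanishing at all these solutions. In the reduced basis it is defined by at most ten independent linear equations, with integer coefficients of size $K^{O(1)}$. By (A.9) and Cramer's rule, $F_{\omega_0}$ is within $\varepsilon K^{O(1)}$ of $\mathcal W$. In particular $\mathcal W\ne0$. We distinguish two cases.

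*Blocks with $\dim\mathcal W\ge2$.* Choose $P\in\mathcal W$ with $\|P\|_{\omega_0}=1$ and with no $p\zeta$ term. Put
$$
\mathcal P(x)=P\bigl(\tfrac12\,x\cdot D^2f(\omega_0)\,x,\ x,\ 1\bigr),\qquad x\in\mathbf R^2 .
$$
The homogeneous parts of $\mathcal P$ of degrees $4,3,2,1,0$ come respectively from the monomials $\zeta^2$, $\zeta y_i$, $y_iy_j$, $y_ip$, $p^2$. Hence $\mathcal M=\sup_{|x|\le3\rho}|\mathcal P(x)|\gg1$.

For a close solution put $x=y/p=Q(\omega_v-\omega_0)$. By (A.9), $\mathcal P(x)=O(\varepsilon\rho^2)=O(\mathcal M/\rho)$. By Markov's inequality, $|\mathcal P|\ll\mathcal M/\rho$ on the whole cell of this solution. By the Remez inequality for polynomials of degree four, such cells form a proportion $O(\rho^{-1/4})=O(K^{-2})$ of the block. These blocks therefore contribute $O(Q^2K^{-2})$ cells.

*Blocks with $\dim\mathcal W=1$.* Here $\mathcal W$ is spanned by a primitive integral form $P$, unique up to sign, with $\|P\|_{\omega_0}\le K^{O(1)}$. In particular $|\det P|\le K^{O(1)}$. Moreover $P$ is within $\varepsilon K^{O(1)}$ of a multiple of $F_{\omega_0}$.

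For any $\omega$, let $c_P(\omega)$ be the coefficient of $p\zeta$ in $P$, and put
$$
r_P(\omega)=\|P-c_P(\omega)F_\omega\|_\omega .
$$
This is comparable to the distance from $P$ to $\mathbf RF_\omega$, and it is the maximum of the absolute values of nine functions from $\mathcal V$. By (A.1) and (A.8),
$$
r_P(\omega)\le\varepsilon K^{O(1)}<\varepsilon^{3/4}\qquad\text{for }|\omega-\omega_0|\le2\rho/Q .
$$

On the other hand, the coefficient of $p^2$ in $P-c_PF_\omega$ is $Q^2P(1,\omega,f(\omega))$, where $P$ is now written in the original coordinates. Since $P$ is integral and non-zero, Lemma A.1(b) and compactness give $\sup r_P\gg Q^2$ on the disc of radius $r_0$ about $\omega_0$. Consequently there is a disc $E$ centered at $\omega_0$, of radius at most $r_0$, which contains the block and on which $\sup_Er_P=\varepsilon^{1/2}$.

Let $\mathcal X_P$ be the union of the blocks belonging to $\pm P$. By Vitali's lemma we can select disjoint discs $E_j$ among theirs so that the discs $3E_j$ cover $\mathcal X_P$. By Lemma A.2(d),
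$$
|\mathcal X_P|\ll\varepsilon^{1/(4m)}\sum_j|E_j| .
$$
By Lemma A.3, $\beta(\omega,Q)\ll K$ on half of each $E_j$. Let $\mathcal Y_P$ be the union of these halves.

The sets $\mathcal Y_P$ for different $\pm P$ are disjoint. Indeed, at a common point $\omega$ both forms are within $\varepsilon^{1/2}$ of multiples of $F_\omega$. By the bound on their determinants, both have norm at most $K^{O(1)}$ there. In a reduced basis of $M_{\omega,Q}\mathbf Z^4$, their coefficient vectors are integral and have all $2\times2$ minors at most $\varepsilon^{1/2}K^{O(1)}<1$. So the two forms are proportional.

It follows that
$$
\sum_{\pm P}|\mathcal X_P|\ll\varepsilon^{1/(4m)}\sum_{\pm P}|\mathcal Y_P|\ll\varepsilon^{1/(4m)}\le K^{-2}.
$$
These blocks also contain $O(Q^2K^{-2})$ cells, and the proof of Lemma 4.2 is complete. ∎
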